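# The ground state of a nematic around a spherical colloid, and inside a droplet, with planar anchoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all global minimizers of the one-constant Oseen–Frank energy outside and inside a ball with degenerate planar anchoring, for every anchoring strength and with no symmetry assumption. Up to rotation there is exactly one minimizer. It is the axially symmetric quadrupole outside the ball and the untwisted bipolar configuration inside. For strong anchoring it has exactly two singularities, at antipodal boundary points. The proof is a nonlocal calibration, based on a sharp isoperimetric inequality for unit vector fields on the sphere. As a consequence we identify the large-particle limit of Landau–de Gennes minimizers.

## 1. Introduction

Which defects does a nematic liquid crystal form around a colloidal particle? Alouges, Chambolle and Stantejsky [ACS] answer this at leading order, for normal anchoring in a magnetic field, by a Γ-limit made of lines and surfaces. They need no symmetry assumption, but, as they point out, their limit does not locate point defects. The results that do count and locate point defects assume symmetry. We remove that assumption for planar anchoring, the other standard anchoring condition, in the absence of a field.

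Let $\Omega$ be either $\{|x|>1\}$ (a colloid) or $\{|x|<1\}$ (a droplet) in $\mathbb R^3$. Let $\mathcal A$ be the set of all $n\in H^1_{\rm loc}(\Omega;\mathbb S^2)$ with $\nabla n\in L^2(\Omega)$. For $0<w<\infty$ put
$$
E_w(n)=\int_\Omega|\nabla n|^2+w\int_{\partial\Omega}(n\cdot x)^2 .
$$
For $w=\infty$, let $E_\infty(n)=\int_\Omega|\nabla n|^2$ if $n\cdot x=0$ on $\partial\Omega$, and $E_\infty(n)=+\infty$ otherwise.

We write $r=|x|$, and $\theta$ for the angle between $x$ and $e_3$. The unit vector $e_\theta$ points in the direction of increasing $\theta$, and $e_\rho$ points away from the vertical axis.

**Theorem 1.** *For either domain and every $w\in(0,\infty]$ there is a map*
$$
n_w=\cos\phi_w(r,\theta)\,e_3-\sin\phi_w(r,\theta)\,e_\rho \tag{1.1}
$$
*such that the minimizers of $E_w$ in $\mathcal A$ are exactly the maps $x\mapsto Rn_w(R^{-1}x)$, $R\in SO(3)$. Moreover:*

1. *$\phi_w$ is odd under $\theta\mapsto\pi-\theta$, and $0\le\phi_w\le\frac\pi2-\theta$ for $\theta\le\frac\pi2$.*
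2. *If $w<\infty$, then $n_w$ is smooth on $\overline\Omega$.*
3. *The map $n_\infty$ is smooth on $\overline\Omega\setminus\{\pm e_3\}$ and equals $-e_\theta$ on $\partial\Omega$. Thus every minimizer of $E_\infty$ has two antipodal boundary singularities (boojums) and no others.*
4. *For the colloid, $n_w\to e_3$ at infinity. Thus there is exactly one minimizer for each prescribed far-field direction.*

These are the quadrupolar colloid observed by Poulin and Weitz [PW] and the classical bipolar droplet [W].

### Previous results

For the droplet with $w=\infty$, Bronsard, Colinet and Stantejsky [BCS] developed the regularity theory up to the boundary and gave sufficient conditions for symmetry. They proved that there are exactly two antipodal singularities *under a symmetry assumption*. Theorem 1 proves the symmetry, and also uniqueness. Landau–de Gennes limits with planar anchoring are studied in [BLS, TY].

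For colloids, Alama, Bronsard, Lamy and Venkatraman [ABLV] obtained far-field expansions. They note that it is unknown whether minimizers inherit the symmetry of the particle. For normal anchoring, Alama, Bronsard and Lamy [ABL] found exactly one point defect within the axially symmetric class.

The classical symmetry theorems for three-dimensional harmonic maps concern the explicit map $x/|x|$ [BCL, Lin], or Dirichlet data in a hemisphere [SS]. Here no formula for the minimizer is available, the boundary values are unknown, and folding $n_3$ to $|n_3|$ destroys tangency. Di Fratta, Slastikov and Zarnescu [DSZ] recently gave a computer-assisted proof of axial symmetry for a different problem, with $\mathbb S^4$-valued tensors in a ball and smooth minimizers.

To my knowledge, Theorem 1 is the first determination of a global minimizer with point defects around a colloid that assumes no symmetry. It does not settle the corresponding question of [ABL] for normal anchoring.

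### Method

We construct an axially symmetric solution whose angle $\omega$ to the radial direction increases from pole to pole on each sphere $|x|=r$, and obeys a differential inequality (Section 4). The rotations of this solution then foliate $\Omega\times\mathbb S^2$, away from the origin. Weierstrass's method of fields, applied in the radial direction only, reduces the theorem to a minimization problem on each sphere (Section 5).

That problem is the main step (Sections 2 and 3). It resembles the problem of chiral skyrmions in the plane, recently solved by pointwise calibrations [Du, DMSS, Li]. Our calibration is nonlocal: it applies an isoperimetric inequality to the sublevel sets of $|n\cdot x|$. The ideas of growing the holes that carry vorticity, and of integrating over levels, come from the Ginzburg–Landau lower bounds of Sandier [S] and Jerrard [J]. Here they must be carried out with no error term.

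### Notation

Given $\phi$, set $\omega=\theta+\phi$. Then (1.1) reads $n=\cos\omega\,\xi-\sin\omega\,e_\theta$, where $\xi=x/r$. We abbreviate
$$
\sigma=\sin\theta,\quad \kappa=\cot\theta,\quad S=\sin\omega,\quad C=\cos\omega,\quad s=\sin\phi,\quad c=\cos\phi,
$$
$$
\alpha=\partial_\theta\omega,\qquad \beta=S/\sigma .
$$
The addition formulas give
$$
c\beta=S^2+SC\kappa,\qquad \mathcal N:=\kappa+\frac{sc}{\sigma^2}=2S^2\kappa+SC(\kappa^2-1). \tag{1.2}
$$
On $\mathbb S^2$, $|O|$ and $P(O)$ denote area and perimeter. The gradient of a tangent field is its covariant derivative.

## 2. An isoperimetric inequality for unit vector fields

**Lemma 2.** *Let $O\subset\mathbb S^2$ be open with smooth boundary, and let $T$ be a smooth unit tangent field near $\overline O$. For $0\le\vartheta\le\varrho\le\pi/2$,*
$$
\int_O\big(\sin\varrho\,|\nabla T|-\cos\varrho\big)_+\ \ge\ (\cos\vartheta-\cos\varrho)\,|O|-(\sin\varrho-\sin\vartheta)\,P(O). \tag{2.1}
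$$
*Equality holds for $T=\pm e_\theta$ on the band $O=\{\vartheta<\theta<\pi-\vartheta\}$.*

*Proof.* On the band, $|\nabla T|=|\cot\theta|$, and both sides equal $4\pi(1-\cos(\varrho-\vartheta))$.

Suppose (2.1) fails. Fix $\varrho$ and put $\Psi=(\sin\varrho\,|\nabla T|-\cos\varrho)_+$. For small $\delta>0$, the functional
$$
\mathcal G(W,\vartheta)=\int_W(\Psi+\delta)+(\sin\varrho-\sin\vartheta)P(W)-(\cos\vartheta-\cos\varrho)|W|
$$
has negative infimum over $\vartheta\in[0,\varrho]$ and sets $W\subset O$ of finite perimeter.

Since $\mathcal G\ge-4\pi(\cos\vartheta-\cos\varrho)$, the angle $\vartheta$ stays away from $\varrho$ along a minimizing sequence. The perimeters are therefore bounded, and there is a minimizer $(W,\vartheta)$ with $\vartheta<\varrho$ and $|W|>0$. Differentiating in $\vartheta$ from the right gives
$$
\cos\vartheta\,P(W)\le\sin\vartheta\,|W|. \tag{2.2}
$$

*Regularity.* Extend the outer normal of $O$ to a smooth field of length at most one. The divergence theorem gives $P(O)\le P(W'\cup O)+\Lambda_0|W'\setminus O|$ for every $W'$ of finite perimeter. By submodularity of perimeter,
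$$
P(W'\cap O)\le P(W')+\Lambda_0|W'\setminus O|.
$$
Comparing $W$ with $W'\cap O$, we find $P(W)\le P(W')+\Lambda|W\triangle W'|$ for a constant $\Lambda$ and all $W'\subset\mathbb S^2$.

By the regularity theorem for almost minimizers of perimeter ([T], [M, Part III]), such a set is, up to a null set, open and bounded by finitely many disjoint $C^1$ Jordan curves. Their distributional curvature is bounded by $\Lambda$, so they are $C^{1,1}$.

*Topology.* Some connected component $W_0$ of $W$ also satisfies (2.2). Its complement consists of discs $D_i$ with boundaries $\Gamma_i$. Let $d_i\in\mathbb Z$ be the index of $T$ around $D_i$. The Gauss–Bonnet and Poincaré–Hopf theorems give
$$
\int_{\Gamma_i}\langle\nabla_{\dot\Gamma_i}T,T^\perp\rangle=2\pi d_i-|D_i|,\qquad \sum_i(2\pi d_i-|D_i|)=|W_0| .
$$
The set $I=\{i:d_i\ge1\}$ is thus nonempty. Let $\Gamma=\bigcup_{i\in I}\Gamma_i$, let $L\le P(W_0)$ be its length, and put
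$$
Q=\sum_{i\in I}(2\pi d_i-|D_i|),\qquad K=\sum_{i\in I}(2\pi-|D_i|).
$$
Clearly $Q\ge K$. Also $Q\ge|W_0|$, because the omitted terms are negative. Using (2.2) for $W_0$,
$$
\begin{aligned}
\int_\Gamma\Psi&\ge Q\sin\varrho-L\cos\varrho\\
&\ge(\sin\varrho-\sin\vartheta)K+\sin\vartheta\,|W_0|-L\cos\varrho\\
&\ge(\sin\varrho-\sin\vartheta)K+(\cos\vartheta-\cos\varrho)L .
\end{aligned}\tag{2.3}
$$

*Variation.* Move $\Gamma$ into $W_0$ with unit normal speed. The area changes at rate $-L$. By Gauss–Bonnet, the perimeter changes at rate $K$. By (2.3), $\mathcal G$ changes at a rate at most $-\delta L<0$. This contradicts minimality. ∎

## 3. The minimization problem on a sphere

For $m:\mathbb S^2\to\mathbb S^2$, let $\gamma_m(\xi)\in[0,\pi]$ be the angle between $\xi$ and $m(\xi)$.

**Proposition 3.** *Let $\omega\in C^2([0,\pi])$ satisfy $\omega(0)=0$, $\omega(\pi-\theta)=\pi-\omega(\theta)$ and $\omega'>0$. Assume that*
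$$
\omega\ge\theta\quad\text{and}\quad\alpha\le c\beta\qquad\text{on }(0,\pi/2]. \tag{3.1}
$$
*Let $V\in C^1([0,\pi])$ satisfy $V(\pi-\gamma)=V(\gamma)$ and*
$$
V'(\omega(\theta))=2(\omega''+\kappa\omega'-\mathcal N). \tag{3.2}
$$
*Then $m_\omega=\cos\omega\,\xi-\sin\omega\,e_\theta$ minimizes*
$$
J(m)=\int_{\mathbb S^2}|\nabla m|^2+V(\gamma_m)
$$
*among all $m\in H^1(\mathbb S^2;\mathbb S^2)$, of any degree.*

Equation (3.2) is the Euler–Lagrange equation of $J$ for $m_\omega$. So the proposition says that a monotone critical profile satisfying (3.1) is a global minimizer.

*Proof.* In Steps 1–3 all functions of $\theta$ are defined on $(0,\pi/2]$.

**Step 1. An integral bound.** Put
$$
F=\alpha^2+\beta^2-2c\alpha\beta\ge0,\qquad Z(\theta)=\int_\theta^{\pi/2}\frac F\sigma .
$$
We claim that
$$
2CZ\le c\beta^2. \tag{3.3}
$$
Let $L=\int_\theta^{\omega}dt/\sin t\ge0$ and $\Xi=\beta^2\cos\theta+S^2L$. Then $CL\le\int_\theta^\omega\cot t\,dt=\log\beta$, so $2CL+1\le2\beta$. Using $c=C\cos\theta+S\sigma$,
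$$
\Xi'=\frac{2C\cos\theta\,\alpha\beta-2\beta^2}{\sigma}+S\alpha(2CL+1)
\le\frac{2c\alpha\beta-2\beta^2}{\sigma}\le-\frac{2F}\sigma .
$$
The last inequality is $\alpha^2\le c\alpha\beta$. Since $\Xi(\pi/2)=0$, we get $2Z\le\Xi$. Finally,
$$
C\Xi\le C\beta^2\cos\theta+S^2\beta=c\beta^2,
$$
which proves (3.3).

**Step 2. The multipliers.** Put $H=S^2\kappa$ and
$$
\chi=\frac{\alpha}{2S^2+2(H-\sigma Z)\cot\omega}=\frac{\alpha}{2c\beta-2CZ/\beta}.
$$
By (3.3), the denominator lies in $[c\beta,2c\beta]$. Hence $0<\inf\chi\le\chi\le1$. Define the nonnegative functions
$$
\lambda=2\chi\alpha\cot\omega,\qquad k=2(1-\chi)S^2\alpha,\qquad \nu=F+\lambda\sigma Z .
$$
The choice of $\chi$ gives
$$
\lambda(H-\sigma Z)+2S^2\alpha-k=\alpha^2. \tag{3.4}
$$
By (1.2), $H'=\alpha^2-F-2S^2\alpha$. Therefore
$$
H'=\lambda H-\nu-k,\qquad Z'=\lambda Z-\nu/\sigma. \tag{3.5}
$$

Next set
$$
a(\theta)=\exp\Big(-\int_\theta^{\pi/2}\lambda\Big),\qquad b=\frac\nu a,\qquad D(\theta)=a(\theta)\int_\theta^{\pi/2}\frac ka .
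$$
Since $\lambda=\chi\,(\log S^2)'$, both $a$ and $S^2/a$ are nondecreasing, and $a(0^+)=0$. Integrating (3.5) from $\pi/2$, where $H=Z=0$, gives
$$
H=D+a\int_\theta^{\pi/2}b,\qquad Z=a\int_\theta^{\pi/2}\frac{b(\varrho)}{\sin\varrho}\,d\varrho. \tag{3.6}
$$
In particular $0\le D\le H$. The function $\lambda H$ is bounded, so $D'=\lambda D-k$ is bounded. Also $D(0^+)=D(\pi/2)=0$.

Put
$$
\ell=2S^2\alpha+D'=2\chi S^2\alpha+\lambda D\ge0 .
$$
By (3.4) and (3.6),
$$
a'(\theta)\int_\theta^{\pi/2}b(\varrho)\Big(1-\frac{\sin\theta}{\sin\varrho}\Big)d\varrho=\lambda(H-D-\sigma Z)=\alpha^2-\ell. \tag{3.7}
$$
Finally, define $N$ by $N(0)=0$ and
$$
N'(\theta)=a'(\theta)\int_\theta^{\pi/2}b(\varrho)\,\frac{\cos\theta-\cos\varrho}{\sin\varrho}\,d\varrho. \tag{3.8}
$$
This is legitimate because the right side lies in $[0,\lambda H]$.

**Step 3. A pointwise inequality.** For $y\ge0$ let
$$
\Phi(y)=\int_0^{\pi/2}b(\varrho)\,(y-\cot\varrho)_+\,d\varrho .
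$$
We claim that, for fixed $\theta$, the function $y\mapsto S^2y^2-2Dy-2a\Phi(y)$ attains its minimum on $[0,\infty)$ at $y=\cot\theta$.

By (3.6), $\Phi'(\cot\varrho)=((H-D)/a)(\varrho)$. So the derivative of this function at $y=\cot\varrho$, divided by $2a(\theta)$, equals
$$
\cot\varrho\left[\frac{S^2}{a}(\theta)-\frac{S^2}{a}(\varrho)\right]+\left[\frac Da(\varrho)-\frac Da(\theta)\right].
$$
Both brackets are nonpositive for $\varrho>\theta$ and nonnegative for $\varrho<\theta$. This proves the claim.

Write $I(\theta)=\int_\theta^{\pi/2}b(\varrho)\cot\varrho\,d\varrho$. Evaluating the minimum with (3.6) yields
$$
S^2y^2-2Dy\ \ge\ 2a\Phi(y)+2aI-S^2\kappa^2, \tag{3.9}
$$
with equality at $y=\cot\theta$.

**Step 4. Decomposing the energy.** Smooth maps are dense in $H^1(\mathbb S^2;\mathbb S^2)$ [SU], so we may assume that $m$ is smooth. Write $m=f\xi+X$ with $X$ tangent. In an orthonormal tangent frame $(t_i)$,
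$$
\partial_im=(\partial_if-X\cdot t_i)\,\xi+f\,t_i+\nabla_iX .
$$
One integration by parts gives
$$
\int|\nabla m|^2=8\pi+\int|\nabla f|^2+|\nabla X|^2-|X|^2-4X\cdot\nabla f. \tag{3.10}
$$

Define the Lipschitz function
$$
\Theta=\omega^{-1}(\arccos|f|)\in[0,\pi/2].
$$
Below, the functions of Steps 1–3 are evaluated at $\Theta$. In particular $|X|=S$. On $\{\Theta>0\}$ put $T_0=X/|X|$ and $y=|\nabla T_0|$. Where also $f\ne0$, put $T=-\operatorname{sgn}(f)\,T_0$.

The integrand on the right of (3.10) vanishes almost everywhere on $\{\Theta=0\}$. Almost everywhere else it equals
$$
\alpha^2|\nabla\Theta|^2+S^2y^2-S^2-4S^2\alpha\,T\cdot\nabla\Theta .
$$
Terms containing $T$ are read as zero on $\{f=0\}$, where $\nabla\Theta=0$ almost everywhere.

The field $D(\Theta)T$, extended by zero, is Lipschitz on $\mathbb S^2$. Indeed, $D$ is Lipschitz and vanishes at both endpoints, and $Sy\le|\nabla X|$. We subtract twice its divergence, which has integral zero. Since $\ell,D\ge0$ and $\operatorname{div}T\le y$,
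$$
\int|\nabla m|^2\ge8\pi+\int_{\{\Theta>0\}}\alpha^2|\nabla\Theta|^2-2\ell|\nabla\Theta|+S^2y^2-2Dy-S^2. \tag{3.11}
$$

**Step 5. Integrating over levels.** By Sard's theorem, the set
$$
O_\theta=\{\Theta>\theta\}=\{|f|<\cos\omega(\theta)\}
$$
has smooth boundary for almost every $\theta\in(0,\pi/2)$. The field $T_0$ is smooth near its closure. Apply Lemma 2 with $\vartheta=\theta$, multiply by $b(\varrho)/\sin\varrho$, and integrate over $\varrho\in(\theta,\pi/2)$. The part of $\Phi$ with $\varrho<\theta$ is nonnegative, so (3.7) and (3.8) give
$$
a'(\theta)\int_{O_\theta}\Phi(y)\ge N'(\theta)\,|O_\theta|-(\alpha^2-\ell)(\theta)\,P(O_\theta).
$$
Integrate in $\theta$, using $a(0^+)=N(0)=0$, Fubini's theorem and the coarea formula:
$$
\int_{\{\Theta>0\}}a\,\Phi(y)\ge\int_{\{\Theta>0\}}N-(\alpha^2-\ell)|\nabla\Theta|. \tag{3.12}
$$
Combining (3.9), (3.11) and (3.12), we obtain
$$
\int|\nabla m|^2\ge8\pi+\int_{\{\Theta>0\}}\alpha^2(|\nabla\Theta|-1)^2+U(\Theta), \tag{3.13}
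$$
where
$$
U=2N+2aI-\alpha^2-\beta^2 .
$$

For $m=m_\omega$, the function $\Theta$ is the distance to the nearer pole, $T=\nabla\Theta$, and $y=\operatorname{div}T=\cot\Theta$. Each $O_\theta$ is the band of Lemma 2. Every inequality in Steps 4 and 5 is then an equality, so
$$
\int|\nabla m_\omega|^2=8\pi+\int U(\Theta).
$$

**Step 6. Identifying $U$.** By (3.6) and (3.8), $N'=\lambda Z\cos\theta-a'I$. Hence
$$
(N+aI)'=\kappa(\lambda\sigma Z-\nu)=-\kappa F .
$$
Also $(\beta^2)'=2SC\alpha/\sigma^2-2\kappa\beta^2$. With (1.2) and (3.2), this gives
$$
U'=-2\alpha(\alpha'+\kappa\alpha-\mathcal N)=-(V\circ\omega)' .
$$
Thus $U+V\circ\omega$ equals a constant $U_*$, and $U$ extends continuously to $0$.

Since $aI\le Z$, (3.3) gives $U(0)\le-\alpha(0)^2<0$. So (3.13) implies
$$
\int|\nabla m|^2\ge8\pi+\int_{\mathbb S^2}U(\Theta).
$$
The symmetry of $V$ gives $V(\gamma_m)=V(\omega(\Theta))$. We conclude that $J(m)\ge8\pi+4\pi U_*=J(m_\omega)$. ∎

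## 4. The axially symmetric solution

Write $r=e^{\varepsilon\tau}$ with $\tau\ge0$, where $\varepsilon=1$ for the colloid and $\varepsilon=-1$ for the droplet. Put
$$
\mathcal L=\partial_\tau^2+\varepsilon\partial_\tau+\partial_\theta^2+\kappa\,\partial_\theta .
$$
For $w<\infty$, the Euler–Lagrange equations of $E_w$ for a map of the form (1.1) are
$$
\mathcal L\phi=\frac{sc}{\sigma^2},\qquad -\phi_\tau=wSC\quad\text{at }\tau=0. \tag{4.1}
$$
The first equation is equivalent to $\mathcal L\omega=\mathcal N$.

To remove the singularity on the axis, put $\phi=\sigma h$ and regard $\theta$ as the polar angle on $\mathbb S^4$. Then
$$
\frac1\sigma\Big(\mathcal L\phi-\frac{sc}{\sigma^2}\Big)=h_{\tau\tau}+\varepsilon h_\tau+\Delta_{\mathbb S^4}h-2h+\frac{\phi-sc}{\sigma^3}. \tag{4.2}
$$
Both $(\phi-sc)/\sigma^3$ and $SC/\sigma$ are smooth functions of $(\cos\theta,h)$.

**Proposition 4.** *For $0<w<\infty$, problem (4.1) has a solution, odd under $\theta\mapsto\pi-\theta$, with the following properties.*

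1. *The function $h$ is smooth on $[0,\infty)\times\mathbb S^4$. It and each of its derivatives are $O(e^{-2\tau})$. On $\{\tau\ge\delta\}$, $\delta>0$, these bounds are independent of $w$.*
2. *For $0\le\theta\le\pi/2$, we have $0\le\phi\le\pi/2-\theta$ and $0<\alpha\le c\beta$.*

We obtain the solution as the limit of a parabolic flow that preserves these inequalities. Let $\mathcal P=\partial_t-\mathcal L$ and $\Sigma=[0,\infty)\times[0,\pi/2]$.

**Lemma 5.** *Let $z_1,\dots,z_k$ be bounded and continuous on $\Sigma\times[0,t_0]$, and smooth for $t,\theta>0$. Suppose that*
$$
\mathcal Pz_i+b_iz_i\ge\sum_{j\ne i}b_{ij}z_j,
$$
*where the $b_i$ are bounded below and the $b_{ij}$ are bounded and nonnegative. Suppose also that:*

- *$z_i\ge0$ at $t=0$ and at $\theta=0$;*
- *at $\theta=\pi/2$, either $z_i\ge0$ or $\partial_\theta z_i=0$;*
- *at $\tau=0$, either $z_i\ge0$ or $\partial_\tau z_i\le w|z_i|$.*

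*Then all $z_i\ge0$.*

*Proof.* Choose $K$ with $K\tanh K>w$, and let $\Lambda=e^{Mt}\cosh(K(\tau-1))$. For $\delta>0$, the functions $z_i+\delta\Lambda$ are positive at $t=0$ and for large $\tau$. Suppose one of them vanishes for a first time.

This cannot happen at $\tau=0$, where its $\tau$-derivative would be negative. At any other possible point, including $\theta=\pi/2$ in the Neumann case, we have $\mathcal P(z_i+\delta\Lambda)\le0$. But at that point
$$
\mathcal P(z_i+\delta\Lambda)\ge\delta\Lambda\Big(M-K^2-K+b_i-\sum_{j\ne i}b_{ij}\Big)>0
$$
if $M$ is large. So $z_i+\delta\Lambda>0$ everywhere. Let $\delta\to0$. ∎

*Proof of Proposition 4.*

**Step 1. A supersolution.** We use a smoothed form of the bispherical ansatz [W]. Choose $\tau_0>0$ with $\sinh2\tau_0=2/w$, and put
$$
\bar\omega=\arg\sinh(\tau+\tau_0+i\theta),\qquad
\bar\phi=\bar\omega-\theta=\arg\big(1-e^{-2(\tau+\tau_0+i\theta)}\big). \tag{4.3}
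$$
With $Y=\tanh(\tau+\tau_0)$, we have $\cot\bar\omega=Y\kappa$. Thus $\theta\le\bar\omega\le\pi/2$ on $\Sigma$. For this profile,
$$
-\bar\omega_\tau=SC(Y^{-1}-Y),\qquad \bar\omega_\theta=SC(\kappa+\kappa^{-1}),\qquad S^2\kappa=SC/Y. \tag{4.4}
$$
The number $Y_0=\tanh\tau_0$ satisfies $Y_0^{-1}-Y_0=w$, so $\bar\phi$ satisfies the boundary condition in (4.1). Since $\bar\omega$ is harmonic in $(\tau,\theta)$, on $\Sigma$ we have
$$
\mathcal L\bar\omega-\mathcal N=SC\big[2-2Y^{-1}-\varepsilon(Y^{-1}-Y)\big]\le SC(2-Y-Y^{-1})\le0 .
$$

**Step 2. The flow.** Solve
$$
\mathcal P\phi=-\frac{sc}{\sigma^2},\qquad -\phi_\tau=wSC\ \text{ at }\tau=0,\qquad \phi|_{t=0}=\bar\phi .
$$
By (4.2), this is a smooth semilinear parabolic problem for $h$ on $[0,\infty)\times\mathbb S^4$, with compatible data. Standard Schauder theory [LSU] gives a unique classical solution, smooth for $t>0$. It continues, with uniform $C^{2,1}$ Hölder bounds, as long as $h$ stays bounded. By uniqueness it depends only on $(t,\tau,\theta)$ and is odd under $\theta\mapsto\pi-\theta$.

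On $\Sigma$, zero is a subsolution and $\bar\phi$ is a supersolution. Lemma 5, applied to differences, gives
$$
0\le\phi\le\bar\phi,\qquad \phi(t+t',\cdot)\le\phi(t,\cdot)\quad\text{for }t'>0 .
$$
The solution is therefore global, and $h$ converges in $C^2_{\rm loc}$ as $t\to\infty$. The limit solves (4.1). Assertion 1 follows from $|h|\le|\bar\phi|/\sigma$, formula (4.3) and elliptic estimates. It remains to bound $\alpha$.

**Step 3. The lower bound.** Differentiating the flow and its boundary condition in $\theta$ gives
$$
\mathcal P\alpha+\frac{2c^2}{\sigma^2}\alpha=\frac{2c\beta}{\sigma^2}>0,\qquad
-\alpha_\tau=w\cos(2\omega)\,\alpha\quad\text{at }\tau=0. \tag{4.5}
$$
We have $\alpha>0$ initially, $\alpha=1+h\ge1$ at $\theta=0$, and $\alpha_\theta=0$ at $\theta=\pi/2$. So $\alpha\ge0$ by Lemma 5.

For the stationary limit, (4.5) excludes an interior zero of $\alpha$. Hopf's lemma excludes a zero at $\tau=0$. Hence $\alpha>0$ in the limit.

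**Step 4. The upper bound.** We prove it together with a bound on $p=-\phi_\tau$. On $\Sigma$ put
$$
d=c\beta-1=sc\kappa-s^2=\frac{sC}\sigma\ge0,\qquad g=s\beta=sc+s^2\kappa\ge0,
$$
and
$$
\zeta=c\beta-\alpha=d-\phi_\theta,\qquad \eta=p-g .
$$
We claim that $\zeta,\eta\ge0$ along the flow. Since $d^2+g^2=s^2/\sigma^2$,
$$
q:=\phi_\tau^2+\phi_\theta^2-\frac{s^2}{\sigma^2}=\eta^2+2g\eta+\zeta^2-2d\zeta. \tag{4.6}
$$

The chain rule gives
$$
\begin{aligned}
\mathcal P(sc)&=4sc\,q+\frac{sc(6s^2-1)}{\sigma^2},&
\mathcal P(s^2)&=-2q\cos2\phi-\frac{s^2(4-6s^2)}{\sigma^2},\\
\mathcal P\phi_\theta&=\frac{2sc\kappa-2c^2\phi_\theta}{\sigma^2},&
\mathcal Pp&=-\frac{p\cos2\phi}{\sigma^2}.
\end{aligned}
$$
Also $\mathcal P(\kappa z)=\kappa\mathcal Pz+(2z_\theta-\kappa z)/\sigma^2$ for any function $z$. Combining these identities,
$$
\mathcal P\zeta+\frac{4-6s^2}{\sigma^2}\zeta=2(1+2d)\,q,\qquad
\mathcal P\eta+\frac{\cos2\phi}{\sigma^2}\eta=\mu q+\frac{4sc}{\sigma^2}\zeta, \tag{4.7}
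$$
where $\mu=2\kappa\cos2\phi-4sc=2(Cc-Ss)/\sigma$. This coefficient satisfies
$$
\mu\ge-2g,\qquad \frac{4sc}{\sigma^2}-2\mu d=4g(1+2d).
$$
Insert (4.6) into (4.7), and use $\zeta=1+d-\alpha$. We get
$$
\mathcal P\zeta+b_1\zeta\ge4g(1+2d)\,\eta,\qquad
\mathcal P\eta+b_2\eta\ge2g(1+3d+\alpha)\,\zeta,
$$
where
$$
b_1=\frac{4-6s^2}{\sigma^2}+4d(1+2d),\qquad b_2=\frac{\cos2\phi}{\sigma^2}-\mu(p+g).
$$
The quotients $s/\sigma$, $p/\sigma$ and $g/\sigma$ are bounded, so $b_1$ and $b_2$ are bounded below. The coupling coefficients are bounded, and they are nonnegative by Step 3.

It remains to check the initial and boundary conditions of Lemma 5. Note that $g=S^2\kappa-SC$.

- At $t=0$, (4.4) gives $\zeta=S^2(1-Y)\ge0$ and $\eta=SC(1-Y)\ge0$.
- At $\theta=0$, we have $\zeta=\eta=0$.
- At $\theta=\pi/2$, symmetry gives $\eta=0$ and $\zeta_\theta=0$.
- At $\tau=0$, (1.2) and (4.5) give $-\zeta_\tau=w(\zeta\cos2\omega+S^2)$, so $\zeta_\tau\le w|\zeta|$.
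- At $\tau=0$, the bound $\omega\le\bar\omega$ gives $S\kappa\le C/Y_0$. Hence $g\le SC(Y_0^{-1}-1)\le wSC=p$, that is, $\eta\ge0$.

Lemma 5 yields $\zeta,\eta\ge0$. Letting $t\to\infty$ gives $\alpha\le c\beta$. ∎

## 5. Proof of Theorem 1

### Finite anchoring strength

Let $w<\infty$, and define $n_w$ by (1.1) and Proposition 4. It is smooth away from the origin. For the colloid, $n_w-e_3=O(r^{-2})$ and $\nabla n_w=O(r^{-3})$. For the droplet, $n_w-e_3=O(r^2)$ and $\nabla n_w=O(r)$. In that case $n_w$ is a Lipschitz weakly harmonic map, so it is smooth at the origin too.

For each $\tau$, the function $\omega(\tau,\cdot)$ is a diffeomorphism of $[0,\pi]$. Define $v$, $G$ and $V$ by
$$
v(\tau,\omega(\tau,\theta))=\omega_\tau(\tau,\theta),\qquad
G(\tau,\gamma)=2\int_{\pi/2}^\gamma v(\tau,\gamma')\,d\gamma',
$$
$$
V=-(G_\tau+\varepsilon G+v^2).
$$
These functions are smooth and $O(e^{-2\tau})$. The function $v$ vanishes at $\gamma=0,\pi$ and is odd about $\pi/2$. So $V$ is even about $\pi/2$. At $\gamma=\omega(\tau,\theta)$,
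$$
V_\gamma=-2(v_\tau+vv_\gamma+\varepsilon v)=-2(\omega_{\tau\tau}+\varepsilon\omega_\tau)=2(\omega_{\theta\theta}+\kappa\omega_\theta-\mathcal N).
$$
By Propositions 3 and 4, the map $n_w(\tau,\cdot)$ therefore minimizes
$$
J_\tau(m)=\int_{\mathbb S^2}|\nabla m|^2+V(\tau,\gamma_m).
$$

Let $\gamma(\xi,n)$ be the angle between $\xi$ and $n$, and put $\mathbf v=v(\tau,\gamma)\nabla_n\gamma$. This vector field on the target sphere is Lipschitz in $n$, because $v$ vanishes at $0$ and $\pi$. For any $n\in\mathcal A$, viewed as a function of $(\tau,\xi)$, we have almost everywhere
$$
r|n_\tau|^2=r|n_\tau-\mathbf v|^2+\partial_\tau\big[rG(\tau,\gamma)\big]+rV(\tau,\gamma). \tag{5.1}
$$
Moreover,
$$
\int_\Omega|\nabla n|^2=\int_0^\infty r\int_{\mathbb S^2}\big(|n_\tau|^2+|\nabla_\xi n|^2\big)\,d\xi\,d\tau .
$$

Now integrate (5.1). We have $rG\to0$ uniformly as $\tau\to\infty$. The boundary condition in (4.1) gives $G(0,\gamma)=w\cos^2\gamma$, so the term at $\tau=0$ cancels the anchoring energy. For $n=n_w$ we have $n_\tau=\mathbf v$. Subtracting the identities for $n$ and $n_w$ gives
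$$
E_w(n)-E_w(n_w)=\int_0^\infty r\,\mathcal R_w(\tau)\,d\tau, \tag{5.2}
$$
where
$$
\mathcal R_w(\tau)=\int_{\mathbb S^2}|n_\tau-\mathbf v|^2+\Big[J_\tau(n(\tau,\cdot))-J_\tau(n_w(\tau,\cdot))\Big].
$$
Both terms of $\mathcal R_w$ are nonnegative. Hence $n_w$ is a global minimizer.

### Strong anchoring

Formula (4.3) with $\tau_0=0$ defines a tangential map of finite energy, since near the poles its gradient is $O(1/|x\mp e_3|)$. Therefore $E_w(n_w)$ is bounded independently of $w$.

By Proposition 4, along some sequence $w_j\to\infty$ the functions $h_{w_j}$ converge in $C^\infty_{\rm loc}(\{\tau>0\})$. Call the limiting map $n_\infty$. Its profile solves the interior equation in (4.1), has the same decay, and satisfies
$$
0\le\phi\le\pi/2-\theta,\qquad 0\le\alpha\le c\beta\qquad\text{for }\theta\le\pi/2 .
$$
As before, (4.5) gives $\alpha>0$ for $\tau>0$, and $n_\infty$ is smooth in $\Omega$.

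The convergence is also weak in $H^1$ near $\partial\Omega$, and $\int_{\partial\Omega}(n_{w_j}\cdot x)^2\to0$. So $n_\infty$ is tangential, which means that $\phi=\pi/2-\theta$ at $\tau=0$. Boundary regularity for this scalar Dirichlet problem shows that $n_\infty$ is smooth up to $\partial\Omega\setminus\{\pm e_3\}$. Its trace $-e_\theta$ is discontinuous at both poles.

Since $\alpha>0$ in the limit, the functions $v$ and $V$ for $w_j$ converge locally uniformly in $\{\tau>0\}$ to those defined by $n_\infty$. Let $n\in\mathcal A$ be tangential, so that $E_{w_j}(n)=E_\infty(n)$. Lower semicontinuity and Fatou's lemma in (5.2) give
$$
E_\infty(n)\ge E_\infty(n_\infty)+\int_0^\infty r\,\mathcal R_\infty(\tau)\,d\tau. \tag{5.3}
$$
Both terms of $\mathcal R_\infty$ are again nonnegative. Hence $n_\infty$ is a global minimizer.

### Uniqueness

Let $w\in(0,\infty]$ and let $n$ be any minimizer. By (5.2) or (5.3), both terms of $\mathcal R_w$ vanish for almost every $\tau$.

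The first term shows that, for almost every $\xi$, the curve $n(\cdot,\xi)$ solves the locally Lipschitz ODE $n_\tau=\mathbf v$ on $(0,\infty)$. By uniqueness for this ODE, there are $\theta_0(\xi)\in[0,\pi]$ and a unit vector $T(\xi)\perp\xi$ such that
$$
n(\tau,\xi)=\cos\omega(\tau,\theta_0(\xi))\,\xi-\sin\omega(\tau,\theta_0(\xi))\,T(\xi). \tag{5.4}
$$
As $\tau\to\infty$, these maps converge in $L^2(\mathbb S^2)$ to $m_0=\cos\theta_0\,\xi-\sin\theta_0\,T$.

The second term gives $J_\tau(n(\tau,\cdot))=J_\tau(n_w(\tau,\cdot))$ for almost every $\tau$. The right side tends to zero, and $V(\tau,\cdot)\to0$ uniformly. Hence $\int_{\mathbb S^2}|\nabla_\xi n|^2\to0$ along a sequence $\tau\to\infty$, and $m_0$ is a constant unit vector.

After a rotation, $m_0=e_3$. Then $\theta_0=\theta$ and $T=e_\theta$ almost everywhere, so (5.4) says that $n=n_w$. Conversely, all rotations of $n_w$ are minimizers, because $E_w$ is rotation invariant. ∎

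## 6. Consequences

### The Landau–de Gennes model

Let $f\ge0$ be the quartic bulk potential of [ACS] on symmetric traceless matrices. It vanishes exactly on the tensors $s_*(n\otimes n-\frac13\mathrm{Id})$ with $n\in\mathbb S^2$. For $\delta>0$ consider
$$
\mathcal F_\delta(Q)=\int_\Omega\frac12|\nabla Q|^2+\frac{f(Q)}{\delta^2}+w\int_{\partial\Omega}\Big|Qx+\frac{s_*}3x\Big|^2 .
$$
For $w=\infty$ the last term is read as a constraint. For the colloid we require $Q-s_*(e_3\otimes e_3-\frac13\mathrm{Id})\in L^6(\Omega)$. The limit $\delta\to0$ describes a large particle or droplet. Put $Q^w=s_*(n_w\otimes n_w-\frac13\mathrm{Id})$.

**Corollary 6.** *Let $Q_\delta$ be global minimizers of $\mathcal F_\delta$. For the colloid, $\nabla Q_\delta\to\nabla Q^w$ in $L^2(\Omega)$ as $\delta\to0$. For the droplet, every sequence $\delta\to0$ has a subsequence along which $Q_\delta$ converges in $H^1$ to a rotation of $Q^w$.*

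*Proof.* On uniaxial tensors $s_*(n\otimes n-\frac13\mathrm{Id})$, the energy equals $s_*^2E_w(n)$. So $\mathcal F_\delta(Q_\delta)\le s_*^2E_w(n_w)$. A subsequence therefore converges weakly to an admissible $Q$ with $f(Q)=0$.

An $H^1$ line field on a bounded, smooth, simply connected domain lifts to an $H^1$ unit vector field [BZ]. Applying this on the sets $\Omega\cap B_R$ gives $Q=s_*(n\otimes n-\frac13\mathrm{Id})$ with $n\in\mathcal A$. By lower semicontinuity, $n$ minimizes $E_w$ and the Dirichlet integrals converge. So the gradients converge strongly.

Theorem 1 identifies $n$ as a rotation of $n_w$. For the colloid, the far-field condition forces $n=\pm n_w$. The limit is then $Q^w$ for every subsequence. ∎

### The far field

**Corollary 7.** *For the colloid and every $w\in(0,\infty]$, there is $q_w>0$ such that*
$$
n_w(x)=e_3-q_w\,\frac{x_3\,(x_1,x_2,0)}{|x|^5}+O(|x|^{-4}).
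$$

*Proof.* By [ABLV, Theorem 1.1 and its corollary for axisymmetric maps], an axially symmetric minimizer equals $e_3$ plus harmonic terms homogeneous of degrees $-2$ and $-3$, up to $O(|x|^{-4})$. The first term vanishes because $n_w(-x)=n_w(x)$. By (1.1) and $n_3-1=O(|x|^{-4})$, the second has the stated form.

On the northern half, $h$ is nonnegative and not identically zero. By (4.2) it satisfies
$$
h_{\tau\tau}+h_\tau+\Delta_{\mathbb S^4}h-2h\le0 .
$$
The strong maximum principle and Hopf's lemma give $h(1,\theta)\ge c_0\cos\theta$ for some $c_0>0$. The function $c_0e^{-3(\tau-1)}\cos\theta$ solves the corresponding linear equation, so it is a lower bound for $h$ on $\tau\ge1$. Hence $q_w>0$. ∎

### Normal anchoring

For the dipole of [ABL], the angle $\omega$ vanishes at both poles of each sphere between the particle and the defect. It is therefore not monotone, and the rotations of the dipole do not foliate $\Omega\times\mathbb S^2$. The present argument does not apply, and the global minimality of the dipole remains open.
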